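# The Jacquet–Langlands correspondence for reductive groups over local fields of non-zero characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Badulescu proved the Jacquet–Langlands correspondence between $GL_n$ and its inner forms in characteristic $p$. We extend it, as a correspondence of stable elliptic characters, to all connected reductive groups, with no hypothesis on $p$ or on ramification. On the way we prove, in the same generality, that irreducible characters are locally integrable and satisfy the elliptic orthogonality relations.

**Résumé.** Nous étendons la correspondance de Jacquet–Langlands en caractéristique $p$ à tous les groupes réductifs connexes, au niveau des caractères elliptiques stables. Nous établissons aussi, sans restriction sur $p$, l'intégrabilité locale des caractères et leurs relations d'orthogonalité.

**Contents.** 1. Introduction. 2. Close local fields and reductive groups. 3. Consequences for representations. 4. Harmonic analysis in any characteristic and on close groups. 5. Proof of the correspondence. 6. Appendix. 7. Bibliography.

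## 1. Introduction

Let $F$ be a non-archimedean local field, $G$ a connected reductive $F$-group, and $G'$ an inner form of $G$, with a fixed inner twist. We use the same letter for a group and its group of $F$-points. Let $D_G$ be the Weyl discriminant and $e(G)$ the Kottwitz sign.

An element $g$ is *regular* if $D_G(g)\neq0$. It is *strongly regular* if its centralizer is a maximal torus, and *elliptic* if moreover this torus is compact modulo the centre. For strongly regular $g\in G$ and $g'\in G'$, write $g\leftrightarrow g'$ if the twist makes them conjugate over $\bar F$. For $G'=G$ this is stable conjugacy, and a function is *stable* if it is constant on stable classes.

The character of $\pi$ is denoted by $\chi_\pi$. *Virtual representations* have integer coefficients and *virtual characters* have complex coefficients. Let $\mathcal E(G)$ be the space of elliptic virtual characters, introduced by Arthur and defined here in Section 3. It contains the characters of all essentially square-integrable representations. Let $\mathcal E^{st}(G)$ be the subspace of its stable elements.

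**Theorem 1.1.** *Suppose that $F$ has characteristic $p>0$.*

*a) There is a unique linear isomorphism $\mathbf C:\mathcal E^{st}(G)\to\mathcal E^{st}(G')$ such that*
$$\Theta(g)=e(G)e(G')\,\mathbf C(\Theta)(g')$$
*for all $g\leftrightarrow g'$, elliptic or not.*

*b) For each $\Theta\in\mathcal E(G)$ there is a unique $\Theta^{st}\in\mathcal E^{st}(G)$ whose value at an elliptic element is the mean of $\Theta$ over the conjugacy classes in its stable class. If $\Theta$ is stable on the elliptic set, then $\Theta=\Theta^{st}$.*

*c) Every irreducible essentially square-integrable $\pi$ occurs in $\chi_\pi^{st}$ with a positive coefficient. The coefficients of essentially square-integrable representations in $\chi_\pi^{st}$ and $\mathbf C(\chi_\pi^{st})$ lie in $N^{-1}\mathbb Z$, where $N$ depends only on the absolute root system.*

For $G=GL_n(F)$ and $G'=GL_r(D)$, the two spaces are spanned by the essentially square-integrable characters, and the sign is $(-1)^{n-r}$. The construction then returns the bijection of [Ba2] (Corollary 5.6). For other groups one cannot expect a bijection between irreducible representations, and we do not construct $L$-packets.

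In characteristic zero, a) and b) are due to Arthur [Ar2], with the fundamental lemma as an input; see also [MW]. We use that case in the proof. We also need two statements of independent interest. In the second, $\bar G$ is the quotient of $G$ by a cocompact lattice in its centre, and $\langle\ ,\ \rangle$ is the elliptic scalar product (see the Appendix).

**Theorem 1.2.** *For every $F$ and $G$, the character of an irreducible smooth complex representation of $G$ is given, as a distribution, by a locally integrable function.*

**Theorem 1.3.** *For every $F$ and $G$, the irreducible characters of $\bar G$ are square-integrable on the elliptic set, and*
$$\langle\chi_\pi,\chi_\rho\rangle=EP(\pi,\rho):=\sum_j(-1)^j\dim\operatorname{Ext}^j_{\bar G}(\pi,\rho).$$

In characteristic zero, Theorem 1.2 is due to Harish-Chandra [HC1]. In characteristic $p$ it was known:

- for $GL_r(D)$ and $SL_r(D)$, by Lemaire (see [Le] and its references);
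- for large $p$, by Cluckers, Gordon and Halupczok [CGH];
- under hypotheses which include $p\nmid|W|$, with $W$ the Weyl group, by Tsai [Ts].

Another approach is being developed in [AAGKS], [AGKS1] and [AGKS2]. Theorem 1.3 was conjectured by Kazhdan and proved in characteristic zero in [SS] and [Bz]. For the discrete series of $GL_r(D)$ in characteristic $p$, orthogonality is proved in [Ba1] and [Ba2].

As in [Ba2], we follow Kazhdan [Ka1] and approximate $F$ by fields $F_i$ of characteristic zero. This gives a square
$$\begin{array}{ccc}G_i&\xrightarrow{\ \ 1\ \ }&G'_i\\ {\scriptstyle 2}\big\uparrow&&\big\uparrow{\scriptstyle 2'}\\ G&\dashrightarrow&G'\end{array}$$
in which arrow 1 is Arthur's transfer. There are three obstacles.

- The vertical arrows come from Hecke algebras, whereas the theorem concerns values of characters. We relate the two by placing all the groups in one family, over a ring introduced by Li-Huerta [LH].

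- To descend along $2'$, the level of the transfer must be bounded independently of $i$. In [Ba2] this is done with Godement–Jacquet factors, which we do not have. Instead, a character formula of Hansen, Kaletha and Weinstein [HKW] shows that the part of high level is either zero or of norm at least $1/N$.

- To see that this norm is small, one must prevent mass from escaping to the singular set as $i\to\infty$. This requires orthogonality over $F$. In [Ba2] orthogonality on $G'$ is a consequence of the comparison. Here it has to be proved first.

Sections 2 and 3 construct the vertical arrows. Theorems 1.2 and 1.3 are proved in §§4.1–4.3, independently of those sections. The rest of Section 4 compares characters over close fields, and Section 5 proves Theorem 1.1.

## 2. Close local fields and reductive groups

A Hecke algebra isomorphism over close fields was constructed in [Ka1] for split groups, in [Ba2] for $GL_r(D)$, and by Ganapathy [Ga] in general. We need one that is compatible with algebraic constructions, so we prove it again in that form.

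### 2.1. Preliminaries on families of close fields

Write $F=F_\infty=\mathbb F_q((\varpi))$. For $i\geq1$, take the unramified extension of $\mathbb Q_p$ with residue field $\mathbb F_q$ and adjoin an $i$-th root of $p$, again denoted by $\varpi$. Call the resulting field $F_i$. Then $O_{F_i}/\varpi^i=O_F/\varpi^i$.

Teichmüller expansions identify $\bigsqcup_{i\leq\infty}F_i$ with $F\times(\mathbb N\cup\{\infty\})$. The fibrewise operations are continuous for the product topology. Let $R$ be the ring of germs at $\infty$ of continuous sections. It is a henselian local ring with residue field $F$ ([LH]; see [BI, §2.1]).

Let $X$ be a quasi-projective $R$-scheme of finite presentation. It has a set $X_i$ of $F_i$-points for large $i$, and $X_\bullet=\bigsqcup X_i$ is locally compact. Elements of $X(R)$ are germs of convergent sequences. "Large $i$" includes $i=\infty$, and we discard finitely many indices whenever convenient. We use three facts.

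**(F1)** If $X$ is projective, then $X_\bullet$ is compact. In particular, $X_\infty=\emptyset$ implies $X_i=\emptyset$ for large $i$.

**(F2)** Points over $F$ lift to $R$ along smooth morphisms. If $X$ is smooth, étale coordinates identify a neighbourhood in $X_\bullet$ of a point of $X_\infty$ with (a ball)$\times\{i\geq i_0\}$. The measure attached to a nowhere vanishing top form becomes a fixed multiple of Haar measure. In suitable coordinates a smooth morphism is a projection, so it pushes locally constant densities of compact support forward to densities of the same kind.

These statements are Hensel's lemma, whose radius of validity depends only on the valuations of the coefficients and of the Jacobian.

**(F3)** A finite Galois extension $E/F$ lifts to a Galois cover $R_E/R$. Its fibres $E_i$ are fields, by (F1) applied to the intermediate covers. Their absolute values are uniformly comparable to the sup norm in a basis, because the norm form is continuous and non-zero on the compact unit sphere. Thus bounded sequences in the $E_i$ have convergent subsequences.

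### 2.2. Lifting the groups

By smoothness of the relevant schemes [SGA3, XI, XXIV], $G$ lifts to a reductive group scheme over $R$, split by some $R_E$. The inner twist defining $G'$ also lifts. So does a maximal split torus $S$, with its centralizer $M$ and opposite minimal parabolic subgroups $P=MU$ and $\bar P=M\bar U$. We keep the same letters for the lifts.

By (F3), the character lattice of an $R$-torus, with its Galois action, is the same in all fibres. By (F1), applied to the scheme of proper parabolic subgroups of $M$, the group $M_{ad}$ is anisotropic over $F_i$. Hence $S$ remains maximal split.

The strongly regular locus has a smooth quotient map $G^{sr}\to\mathfrak c$, whose geometric fibres are conjugacy classes. It is a form of $(G/T\times T^{sr})/W\to T^{sr}/W$. The scheme $\mathfrak c$ is the same for $G'$. Therefore (F2) gives:

$$\text{every pair } g\leftrightarrow g' \text{ over } F \text{ lifts to } G(R)\times G'(R) \text{ with } g_i\leftrightarrow g'_i. \tag{2.1}$$

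Embed $G$ in some $GL_d$ over $R$, with $S$ diagonal. Let $K_0$ be the fibrewise intersection of $G$ with $GL_d(O)$, and $K_n$ its principal congruence subgroup of level $n$. We omit the index $i$ when no confusion can arise.

For $n\geq n_0$, the family $K_{n,\bullet}$ lies in the open cell of every standard parabolic subgroup. Uniqueness of block factorization in $GL_d$ then shows that $K_n$ has the Iwahori factorizations. Let $\Lambda^+$ be the finitely generated monoid of dominant cocharacters of $S$, and put $\varpi^\lambda=\lambda(\varpi)$. For $\lambda\in\Lambda^+$, inspection of matrix entries gives
$$\varpi^\lambda(K_n\cap P)\varpi^{-\lambda}\subset K_n,\qquad \varpi^{-\lambda}(K_n\cap\bar P)\varpi^{\lambda}\subset K_n.\tag{2.2}$$
All levels below are at least $n_0$.

### 2.3. A uniform Cartan decomposition

**Lemma 2.1.** *There is a compact set $\Omega\subset G_\bullet$ such that, for large $i$,*
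$$G_i=P_i\,\Omega_i=\bigcup_{\lambda\in\Lambda^+}\Omega_i\,\varpi^\lambda\,\Omega_i.$$

**Proof.** By (F1), the total space of each flag variety is covered by finitely many compact subsets of translates of the open cell. This gives the first equality.

Let $\delta(g)$ be the determinant of $\operatorname{Ad}(g):\mathfrak u\to\mathfrak g/\bar{\mathfrak p}\simeq\mathfrak u$. It transforms by characters under $\bar P$ on the left and $P$ on the right. By the Bruhat decomposition it is non-zero exactly on $\bar UMU$. Choose a finite set $X\subset G(R)$ such that, for each $g\in G_\bullet$, both $Xg$ and $gX$ meet this cell.

Given $g$, choose $x,y\in X$ maximizing $|\delta(xgy)|$, and write $xgy=\bar umu$. The point $gyP$ lies in the set of cosets $zP$ satisfying
$$|\delta(xz)|\geq|\delta(x'z)|\quad\text{for all }x'\in X.$$
This set is compact and is contained in $x^{-1}\bar UP/P$. So $\bar u$ lies in a fixed compact set, and symmetrically so does $u$. Weyl group representatives lift to $R$. It therefore suffices to show that $M_\bullet$ is compact modulo the elements $\varpi^\lambda$, $\lambda\in X_*(S)$.

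Take a sequence $m_i\in M_i$. After multiplying by such elements, we may assume that all rational characters of $M$ are bounded on it. Taking norms, the same holds for all characters over $E$. Write $m_i=k_it_ik'_i$ by the Cartan decomposition of the split group $M(E_i)$.

Suppose that $t_i$ is unbounded. Along a subsequence, a fixed root $\beta$ of $M$ maximizes $|\beta(t_i)|$, and $|\beta(t_i)|\to\infty$. We may also assume
$$k_i\to k,\qquad k_i'\to k',\qquad \beta(t_i)^{-1}\operatorname{Ad}(t_i)\to\xi .$$
Here $\xi$ is scalar on each weight space of $\operatorname{Lie}M$, and equals $1$ on the line of weight $\beta$.

For $x\in M(R)$ we have $|\operatorname{tr}\operatorname{Ad}(x_im_i)|\leq1$, because $M_{ad}(F_i)$ is compact. Hence $\operatorname{tr}(\operatorname{Ad}(k'xk)\xi)=0$ for all $x\in M(F)$. By Zariski density, $\operatorname{tr}(\operatorname{Ad}(t)\xi)=0$ for all $t$ in the maximal torus. This contradicts the linear independence of characters. ∎

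### 2.4. The Hecke algebras

Put $\bar G_i=G_i/Z_0$, with $Z_0$ as in the Appendix, and give $K_0$ volume $1$. Let $e_n$ be the idempotent attached to $K_n$, and put $H_{n,i}=e_nC_c^\infty(\bar G_i)e_n$. This algebra has the usual involution and the trace $f\mapsto f(1)$.

By lifting coset representatives, each $f\in H_{n,\infty}$ extends to a locally constant function $(f_i)$ of compact support on $\bar G_\bullet$. Such a function vanishes for large $i$ if it vanishes for $i=\infty$. Together with (F2), this shows that for large $i$ the function $f_i$ is well defined and lies in $H_{n,i}$. It also shows that $f\mapsto f_i$ respects any prescribed finite list of linear combinations, products, adjoints and traces.

**Theorem 2.2.** *Fix $n$. For large $i$ there are isomorphisms $\zeta_i:H_{n,\infty}\to H_{n,i}$ of algebras with involution and trace such that, for each $f$, we have $\zeta_i(f)=f_i$ for large $i$. Two such sequences agree for large $i$.*

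**Proof.** Choose a finite set $X\subset G(R)$ with $\Omega\subset K_nX\cap XK_n$. Choose $m\geq n$ with $x^{\pm1}K_mx^{\mp1}\subset K_n$ for all $x\in X$.

The algebra $H_{m,\infty}$ is finite over a finitely generated central subalgebra [Be], hence finitely presented. Sending each of finitely many generators $f$ to $f_i$ therefore defines, for large $i$, a homomorphism $\zeta_i:H_{m,\infty}\to H_{m,i}$. For large $i$ it respects the involution, fixes $e_n$, and sends any given $f$ to $f_i$. We restrict it to $H_{n,\infty}$.

By Lemma 2.1, $H_{n,i}$ is spanned by the elements
$$h_i(x,\lambda,y)=e_nx\varpi^\lambda ye_n=(e_nxe_m)(e_m\varpi^\lambda e_m)(e_mye_n),\qquad x,y\in X,\ \lambda\in\Lambda^+ .$$
By (2.2) the middle factor is multiplicative in $\lambda$. Since $\Lambda^+$ is finitely generated, for large $i$ the map $\zeta_i$ sends $h_\infty(x,\lambda,y)$ to $h_i(x,\lambda,y)$ for all triples at once. So $\zeta_i$ is surjective.

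The trace of $h_i(x,\lambda,y)$ vanishes unless $\varpi^\lambda\in x^{-1}K_ny^{-1}Z_0$. This confines $\lambda$, modulo central cocharacters, to a finite set independent of $i$. Hence $\zeta_i$ preserves the trace for large $i$. The trace of $f^*f$ is $\|f\|_2^2$, so $\zeta_i$ is injective. Uniqueness follows from finite generation. ∎

## 3. Consequences for representations

An irreducible representation has *level $\leq n$* if it has a non-zero $K_n$-fixed vector. A virtual character has level $\leq n$ if all its constituents do.

For fixed $n$ and large $i$, Theorem 2.2 gives a bijection $\pi\mapsto\pi_i$ between the irreducible representations of level $\leq n$ of $\bar G$ and of $\bar G_i$. By uniqueness, the bijections for two given levels are compatible for large $i$. We extend them linearly.

Define $\mathcal E(\bar G)$ to be the space of finite sums $\sum c_\pi\chi_\pi$ of irreducible tempered characters for which there exists $f\in C_c^\infty(\bar G)$ with
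$$\operatorname{tr}\pi(f)=\overline{c_\pi}\quad\text{for every irreducible tempered }\pi.\tag{3.1}$$
In characteristic zero this is the span of Arthur's elliptic tempered characters, by the theory of $R$-groups and the trace Paley–Wiener theorem [Ar1]. Let $\mathcal E(G)$ be the sum of the twists of $\mathcal E(\bar G)$ by unramified characters of $G$.

A *block* of $\bar G$ is the part of a Bernstein component of $G$ on which $Z_0$ acts trivially. Decomposing $f$ shows that the block components of an element of $\mathcal E(\bar G)$ again lie in $\mathcal E(\bar G)$.

**Lemma 3.1.** *There is an integer $c$, independent of $n$ and of large $i$, with the following property. If one irreducible representation in a block of $\bar G_i$ has level $\leq n$, then all have level $\leq n+c$.*

**Proof.** Choose $c$ with $x^{\pm1}K_{n+c}x^{\mp1}\subset K_n$ for all $x\in\Omega$ and all $n$. Let $\pi,\rho$ be irreducible and in the same block, with $\pi$ of level $\leq n$.

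Embed $\rho$ in $i_Q\tau$, where $Q$ is standard with Levi subgroup $L$ and $\tau$ is cuspidal. Then $\pi$ is a subquotient of the representation induced from an unramified twist of $\tau$. This representation contains a non-zero $K_n$-invariant function, which is non-zero at some point of $\Omega_i$. Hence $\tau$ has a non-zero vector fixed by $L\cap K_{n+c}$.

Now $\tau$ is a quotient of the Jacquet module $r_Q\rho$. By Jacquet's lemma, $\rho^{K_{n+c}}\to(r_Q\rho)^{L\cap K_{n+c}}$ is surjective. So $\rho^{K_{n+c}}\neq0$. ∎

**Theorem 3.2.** *Fix $n$. For large $i$, the bijection in level $\leq n$ and its inverse preserve temperedness, square-integrability, the pairing $EP$, and membership of $\mathcal E$.*

**Proof.** Complete $H_{n,i}$ to a Hilbert space using its trace. A representation is square-integrable if and only if its module embeds in this completion. It is tempered if and only if its module is unitary and continuous for the operator norm on this completion (see [BHK]). Both conditions are preserved by $\zeta_i$.

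Consider the blocks containing a representation of level $\leq n$. By Lemma 3.1, taking $K_{n+c}$-invariants is an equivalence from their product to the modules over a direct factor of $H_{n+c,i}$. So the Ext groups are computed over $H_{n+c,i}$, and they are preserved.

Let $\mathcal H$ be the summand of $C_c^\infty(\bar G_i)$ belonging to these blocks. In (3.1) we may take $f\in\mathcal H=\mathcal He_{n+c}\mathcal H$. Write $f=\sum a_je_{n+c}b_j$. The element $\sum e_{n+c}b_ja_je_{n+c}$ has the same traces and lies in $H_{n+c,i}$. It can therefore be transported in either direction. ∎

## 4. Harmonic analysis in any characteristic and on close groups

In §§4.1–4.3 the field $F$ is arbitrary.

### 4.1. Three estimates

Let $o$ be a special vertex in the apartment of $S$ in the reduced building, and take it as origin. Let $K$ be the corresponding special maximal compact subgroup. Let $K(n)$ be the congruence subgroups of $K$ defined by a $K$-stable lattice in a faithful representation.

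Fix an irreducible representation $(\pi,V)$. For a facet $\mathfrak f$, write $I_{\mathfrak f}$ for the group $U^{(a)}_{\mathfrak f}$ of [SS, I.2], where $a$ is so large that $V^{I_o}\neq0$. Write $e_{\mathfrak f}$ for its idempotent, and put $I_x=I_{\mathfrak f}$ for $x\in\mathfrak f$.

The group $I_{\mathfrak f}$ contains the groups of the vertices of $\mathfrak f$. For $x$ in the apartment, $I_x$ is the product of its negative root subgroups (in any order), a subgroup of $M$ independent of $x$, and its positive root subgroups. The factor $I_x\cap U_\beta$ is an increasing function of $\beta(x)$.

Put $P_0=I_o\cap P$. The Cartan decomposition then gives:
$$\text{for each }g\in G\text{ there is }k\in K\text{ with }gI_og^{-1}\supset kP_0k^{-1}.\tag{4.1}$$

Fix a compact $K$-bi-invariant set $\omega\subset G$, and put
$$d(x)=\max(0,\operatorname{val}D_G(x)),\qquad T_x=\int_K\pi(kxk^{-1})\,dk .$$

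**Proposition 4.1.** *There is $c_1$ such that $T_xV\subset V^{K(n)}$ whenever $x\in\omega$ and $n\geq c_1(1+d(x))$.*

**Proposition 4.2.** *There are finite $K$-stable subcomplexes $\Sigma_n$, within distance $O(n)$ of $o$, such that $u_n=\sum_{\mathfrak f\subset\Sigma_n}(-1)^{\dim\mathfrak f}e_{\mathfrak f}$ acts as the identity on $V^{K(n)}$.*

**Proposition 4.3.** *There are $C,\epsilon>0$ such that, for all $y\in\omega$ and $s\geq0$,*
$$\operatorname{vol}\{b\in P_0: d(yb)\geq s\}\leq Cq^{-\epsilon s}.$$

Proposition 4.1 is an effective form of Harish-Chandra's submersion principle [HC2]. The resulting effective local constancy of characters is due to [AGKS1]. That paper also proves an effective generation theorem close to the one in our proof of Proposition 4.2. We prove the precise forms we need.

**Proof of 4.1.** For every regular $y\in G(\bar F)$ and every Borel subgroup $B$,
$$(\operatorname{Ad}y^{-1}-1)\mathfrak g+\mathfrak b=\mathfrak g.\tag{4.2}$$
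Indeed, the first summand is the sum of the root spaces of the maximal torus $T$ containing $y$. The $B$ for which (4.2) fails form a closed $T$-stable subset of the flag variety. If it were non-empty it would contain some $B\supset T$, which is absurd.

The maximal minors of $(X,Y)\mapsto(\operatorname{Ad}y^{-1}-1)X+Y$, on $\mathfrak g\oplus\mathfrak p$, are regular functions of $y$. By (4.2) and the Nullstellensatz, the ideal they generate contains a power of $D_G$. For $y=kxk^{-1}$, this linear map is, up to bounded translations, the differential of
$$\Phi_x:K\times P_0\to G,\qquad (k,b)\mapsto kxk^{-1}b .$$
So at every point some maximal minor of $d\Phi_x$ has valuation at most an integer $s=O(1+d(x))$.

Partition $\omega\times K\times P_0$ into finitely many products of coordinate balls. We can arrange that on each of them $\Phi$ is given by restricted power series with integral coefficients, and that Haar measures are constant multiples of the coordinate measures.

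Near a point $z$, vary only the $r=\dim G$ coordinates belonging to such a minor, and let $A$ be the corresponding Jacobian matrix. Taylor's formula gives, for $v\in O^r$,
$$\Phi_x(z+\varpi^{s+1}v)=\Phi_x(z)+\varpi^{s+1}A\,(v+\varpi h(v)),$$
where $h$ has integral coefficients. The map $v\mapsto v+\varpi h(v)$ is an isometric bijection of $O^r$. The image measure is thus uniform on a coset of $\varpi^{s+1}AO^r$, a lattice containing $\varpi^{2s+1}O^r$.

Integrating over the other coordinates, we find that the image $\mu_x$ of Haar measure under $\Phi_x$ is left $K(n)$-invariant for $n\geq2s+O(1)$. For $w\in V^{P_0}$ we have $T_xw=\pi(\mu_x)w$, which therefore lies in $V^{K(n)}$.

By (4.1), the $K$-translates of $V^{P_0}$ span $V$. Since $K$ commutes with $T_x$ and normalizes $K(n)$, the result follows. ∎

**Proof of 4.2.** The norm $\max_\beta|\beta(x)|$ on the apartment defines an invariant metric on the building. Its balls are convex. Indeed, take a point of a segment, and retract onto an apartment containing the segment, from a chamber containing that point. This preserves distances to the point and does not increase the other distances.

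For a sufficiently divisible integer $c_2$, the ball $\Sigma_n$ of centre $o$ and radius $c_2n$ is thus a finite convex subcomplex. By a theorem of Meyer and Solleveld [MS, Theorem 2.12], valid for any such subcomplex, $\pi(u_n)$ is an idempotent with image
$$V_n=\sum_{v\text{ vertex of }\Sigma_n}V^{I_v}.$$
We show that $V^{K(n)}\subset V_n$ if $c_2$ is large.

Choose $c_3$ such that $\beta(x)\leq-c_3n$ implies $I_x\cap U_\beta\subset K(n)$. The space $V^{K(n)}$ is spanned by the $K$-translates of the vectors $e_{K(n)}w$, where $w\in V^{I_x}$ and $x$ lies in the closed positive chamber.

Given such an $x$, define $x'$ by $\alpha(x')=\min(\alpha(x),c_3n)$ for the simple roots $\alpha$. Every root $\beta$ satisfies $\beta(x')\leq\beta(x)$ or $\beta(x')\leq-c_3n$. The product decomposition gives $I_{x'}\subset K(n)I_x$, and hence
$$e_{K(n)}w=e_{K(n)}e_{I_{x'}}w .$$
For large $c_2$ we have $x'\in\Sigma_n$. The right side then lies in the $K$-stable space $V_n$. ∎

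**Proof of 4.3.** The function $D_G$ does not vanish identically on any coset $yP$. Otherwise, take a Borel subgroup $B\subset P$ over $\bar F$. By conjugation invariance $D_G$ would vanish on $ByB$, hence on its closure, which contains $B$. This is false.

So the analytic germ of $b\mapsto D_G(yb)$ is non-zero at every point. Near a given $(y_0,b_0)$, choose coordinates for $b$ such that, for $y=y_0$, this germ is non-zero on the first axis. By Weierstrass preparation, $D_G(yb)$ is a unit times a monic polynomial in the first coordinate, with coefficients analytic in $y$ and the other coordinates.

For a monic polynomial of degree $j\geq1$, the set where its absolute value is at most $t$ lies in $j$ balls of radius $t^{1/j}$. Fubini's theorem and compactness of $\omega\times P_0$ finish the proof. ∎

### 4.2. Local integrability

Approximating a character by truncated averages of matrix coefficients goes back to Harish-Chandra; see [AGKS2] for an effective version. Here we do not bound these averages pointwise. We integrate over $x$ first, so that Proposition 4.3 applies.

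**Proof of Theorem 1.2.** Suppose first that $\pi$ is tempered, and put
$$\Psi_n(x)=\operatorname{tr}\big(\pi(u_n)\pi(x)\big).$$
By Proposition 4.2, for each test function $f$ we have $\int f\Psi_n=\operatorname{tr}\pi(f)$ for large $n$. So it suffices to prove that $\Psi_n$ converges in $L^1(\omega)$.

Since $u_n$ commutes with $K$, we have $\Psi_n(x)=\operatorname{tr}(\pi(u_n)T_x)$. Propositions 4.1 and 4.2 give
$$\Psi_n(x)=\Psi_{n+1}(x)=\operatorname{tr}T_x\quad\text{if }x\in\omega\text{ and }n\geq c_1(1+d(x)).\tag{4.3}$$

Let $\Xi$ be Harish-Chandra's spherical function. We use the following properties [Wa, II.1, III.2]:

- each coefficient of $\pi$ is bounded by a multiple of $\Xi$;
- $\Xi(g^{-1})=\Xi(g)$ and $\int_K\Xi(g_1kg_2)\,dk=\Xi(g_1)\Xi(g_2)$;
- the integral of $\Xi^2$ over $\{g\in\bar G:\operatorname{dist}(o,go)\leq n\}$ grows polynomially in $n$.

There are finitely many orbits of facets, and $\operatorname{tr}\pi(e_{g\mathfrak f}\,x)=\operatorname{tr}\pi(e_{\mathfrak f}\,g^{-1}xg)$. Hence
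$$|\Psi_n(x)|\leq C\int_{\mathcal B_n}\Xi(g^{-1}xg)\,dg,\qquad \mathcal B_n=\{g\in\bar G:\operatorname{dist}(o,go)\leq c_4n\}.$$

Fix $g$. By (4.1), the function $x\mapsto\Xi(g^{-1}xg)$ is right invariant under $kP_0k^{-1}$ for some $k\in K$. Moreover $d(xkbk^{-1})=d(k^{-1}xk\,b)$, and $k^{-1}xk\in\omega$. Averaging over $b\in P_0$ and applying Proposition 4.3, we obtain
$$\int_{\omega\cap\{d\geq s\}}\Xi(g^{-1}xg)\,dx\leq Cq^{-\epsilon s}\int_\omega\Xi(g^{-1}xg)\,dx=Cq^{-\epsilon s}\,\Xi(g)^2\int_\omega\Xi(x)\,dx .$$
The last equality uses the bi-invariance of $\omega$. The constants do not depend on $g$. Integrating over $\mathcal B_n$ gives, for some $\kappa$,
$$\int_{\omega\cap\{d\geq s\}}|\Psi_n(x)|\,dx\leq Cn^\kappa q^{-\epsilon s}.$$
With (4.3) this yields
$$\|\Psi_{n+1}-\Psi_n\|_{L^1(\omega)}\leq Cn^\kappa q^{-\epsilon n/c_1}.$$
The right side is summable, so the tempered case is proved.

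By the Langlands classification, any irreducible character is an integral combination of characters of representations $i_Q\tau$, with $\tau$ essentially tempered. Inflate $\chi_\tau$ to $Q$, where it is locally integrable. The induction formula reads
$$\operatorname{tr}(i_Q\tau)(f)=\int_K\int_Qf(kyk^{-1})\,\chi_\tau(y)\,\delta_Q(y)^{1/2}\,d_ly\,dk .$$
The map $(k,y)\mapsto kyk^{-1}$ is proper. By (4.2) it is submersive outside the null set $D_G(y)=0$. It therefore sends absolutely continuous Radon measures to absolutely continuous Radon measures. ∎

### 4.3. Orthogonality

**Proof of Theorem 1.3.** We follow [SS, III.4], with Theorem 1.2 now available. Let $\bar G_{\mathfrak f}$ be the stabilizer of a facet, a compact open subgroup of $\bar G$. Let $\theta_{\mathfrak f}$ be the character of $\bar G_{\mathfrak f}$ on $V^{I_{\mathfrak f}}$, twisted by the orientation character and extended by zero. Put
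$$f_\pi=\sum_{\mathfrak f\bmod\bar G}(-1)^{\dim\mathfrak f}\operatorname{vol}(\bar G_{\mathfrak f})^{-1}\,\overline{\theta_{\mathfrak f}} .$$

The oriented chains with coefficients in the spaces $V^{I_{\mathfrak f}}$ form a projective resolution of $V$ [SS, II.3.1]. Hence $\operatorname{tr}\rho(f_\pi)=EP(\pi,\rho)$ for every admissible $\rho$.

For elliptic $\gamma$ one has the fixed point formula
$$\chi_\pi(\gamma)=\sum_{\gamma\mathfrak f=\mathfrak f}(-1)^{\dim\mathfrak f}\theta_{\mathfrak f}(\gamma).$$
This is the Hopf trace formula for the resolution, and it holds in any characteristic ([SS, III.4], [MS, §4]). It says that the orbital integral of $f_\pi$ at $\gamma$ is $\overline{\chi_\pi(\gamma)}$.

Now let $Q$ be a proper parabolic subgroup with Levi subgroup $L$, and let $\tau$ be an irreducible representation of $L/Z_0$. Let $\psi$ run over the identity component of the group of unramified characters of $L/Z_0$, a torus of positive dimension. The integer
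$$\operatorname{tr}i_Q(\tau\psi)(f_\pi)=EP(\pi,i_Q(\tau\psi))$$
depends continuously on $\psi$. It is zero for generic $\psi$, since the cuspidal supports then differ. So it is always zero.

Thus the constant term of $f_\pi$ along $Q$ has trace zero in every irreducible representation. By the spectral density theorem, valid in any characteristic [HL], its regular orbital integrals vanish. (One passes from $L$ to $L/Z_0$ by unramified twists.) By parabolic descent, the orbital integrals of $f_\pi$ vanish at all non-elliptic strongly regular elements.

By Theorem 1.2, $\operatorname{tr}\rho(f_\pi)=\int f_\pi\chi_\rho$, and the integral converges absolutely. The Weyl integration formula turns it into $\langle\chi_\pi,\chi_\rho\rangle$. Taking $\rho=\pi$ gives square-integrability. ∎

**Corollary 4.4.** *a) Scalar products of characters of virtual representations are integers, and distinct blocks are orthogonal.*

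*b) The characters of virtual representations of bounded level and bounded norm have only finitely many distinct restrictions to the elliptic set.*

**Proof.** Part a) is immediate. In bounded level one integer $a$ serves for all $\pi$, so the functions $f_\pi$ lie in a finite-dimensional space. Hence so do the restrictions of the $\chi_\pi$. By a), distinct restrictions are at distance at least $1$. ∎

### 4.4. Characters of close groups

We return to the setting of Section 2. Theorems 1.3 and 3.2 show that, for fixed $n$ and large $i$,
$$\|\Theta_i\|=\|\Theta\|\quad\text{for every virtual character }\Theta\text{ of level}\leq n.\tag{4.4}$$

**Proposition 4.5.** *Let $\pi$ be an irreducible representation of $\bar G$. The function equal to $\chi_{\pi_i}$ on each $G_i$ is constant on a neighbourhood in $G_\bullet$ of every regular point of $G_\infty$.*

**Proof.** The function $\chi_\pi$ is locally constant on the regular set. So it suffices to show that $\chi_{\pi_i}(\gamma_i)=\chi_\pi(\gamma_\infty)$ for large $i$, whenever $\gamma\in G(R)$ and $\gamma_\infty$ is regular.

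Let $\pi$ have level $\leq n$, and let $V_i$ be the space of $\pi_i$. Cover $\Omega$ by finitely many sets $K_0x$, with $x\in G(R)$, and put $P_x=x(K_{n+c}\cap\bar P)x^{-1}$. By Lemma 2.1 and (2.2), the $K_0$-translates of the spaces $V_i^{P_x}$ span $V_i$.

By (4.2), the morphism $(k,b)\mapsto k\gamma k^{-1}b$ from $G\times x\bar Px^{-1}$ to $G$ is smooth. By (F2), the image of Haar measure on $K_0\times P_x$ is left $K_m$-invariant, for some $m$ independent of $i$ and $x$.

As in Proposition 4.1, the operator $\int_{K_0}\pi_i(k\gamma_ik^{-1})\,dk$ then has image in $V_i^{K_m}$. So $\operatorname{tr}\pi_i(e_{m'}\gamma_ie_{m'})$ is independent of $m'\geq m$, and it equals $\chi_{\pi_i}(\gamma_i)$. By Theorem 2.2, $\operatorname{tr}\pi_i(e_m\gamma_ie_m)$ is independent of $i$ for large $i$. ∎

### 4.5. Elliptic classes of close groups

We use the averaging operator $J$ and the embeddings $\iota_a,\iota'_a$ of the Appendix.

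**Lemma 4.6.** *Let $T$ be an elliptic maximal torus of $G$ over $F$. Then $T$ and the embeddings $\iota_a,\iota_a'$ lift to $R$ so that, for large $i$, they have the same properties over $F_i$. Moreover $T_\bullet/Z_0$ is compact.*

**Proof.** Lift a strongly regular element of $T$ to $\gamma\in G(R)$, and let $T$ now denote its centralizer. Lift the elements $\iota_a(\gamma_\infty)$ and $\iota'_a(\gamma_\infty)$ to elements having the same image in $\mathfrak c(R)$ as $\gamma$. Conjugation, étale locally, then defines the lifted embeddings.

The Galois modules do not depend on $i$. Hence $T_i$ is elliptic, and the number of classes in a stable class does not depend on $i$. Ellipticity and (F3) also give the compactness.

It remains to see that distinct classes stay distinct. Suppose that $y_i\in G_i$ conjugates $\iota_a(\gamma_i)$ to $\iota_b(\gamma_i)$ for infinitely many $i$. Let $E$ split $T$, and choose a conjugating element $y\in G(R_E)$. Then $y_i=yt_i$, with $t_i\in\iota_aT(E_i)$.

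For $\sigma\in\operatorname{Gal}(E/F)$, the elements $\sigma(t_i)t_i^{-1}=\sigma(y)^{-1}y$ are bounded. So the valuation of $t_i$ stays within bounded distance of the Galois invariants in $X_*(T)_{\mathbb R}$, which are central. After multiplication by elements of $Z_0$, the $y_i$ are bounded. A limit point conjugates $\iota_a(\gamma_\infty)$ to $\iota_b(\gamma_\infty)$ over $F$, so $a=b$. The same argument applies to $G'$. ∎

Let $Y$ be a compact open set of elliptic stable classes over $F$, modulo $Z_0$. The maps $T^{sr}\to\mathfrak c$ are étale. So $Y$ extends to a compact open set $Y_\bullet\subset\mathfrak c_\bullet/Z_0$ which is a finite disjoint union of homeomorphic images of compact open sets $Y_T\subset T_\bullet^{sr}$, with $T$ as in the lemma.

**Proposition 4.7.** *Let $\pi$ be an irreducible representation of $\bar G$.*

*a) If $\gamma'\in G'(R)$ and $\gamma'_\infty$ is elliptic, then $J\chi_{\pi_i}(\gamma_i')=J\chi_\pi(\gamma'_\infty)$ for large $i$.*

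*b) For large $i$, $\|(1-\mathbf 1_{Y_i})\chi_{\pi_i}\|=\|(1-\mathbf 1_Y)\chi_\pi\|$.*

*c) There is $n$ such that, for large $i$, the function $\phi_i=\mathbf 1_{Y_i}J\chi_{\pi_i}$ is orthogonal to every irreducible character of $\bar G'_i$ that is not of level $\leq n$.*

**Proof.** Part a) follows from Proposition 4.5 and Lemma 4.6.

Since $T_\bullet/Z_0$ is compact, the normalized measure on $T_i$ is a fixed multiple of the measure attached to an invariant form. By (F2) and Proposition 4.5, $\|\mathbf 1_{Y_i}\chi_{\pi_i}\|$ is independent of $i$ for large $i$. Together with (4.4), this gives b).

For c), push the densities $\overline{\phi(\iota'_at)}\,|D_G(t)|\,dk\,dt$ on $K'_0\times Y_T$ forward by the smooth maps $(k,t)\mapsto k\,\iota_a'(t)\,k^{-1}$, and add the results. By (F2) we obtain a locally constant function $(f_i)$ of compact support on $G'_\bullet$. It satisfies $\langle\phi_i,\chi_\rho\rangle=\operatorname{tr}\rho(f_i)$ for every irreducible $\rho$. Such a function is bi-invariant under some $K'_n$, with $n$ independent of $i$. ∎

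## 5. Proof of the correspondence

Let $h$ be the order of the automorphism group of the absolute root system, and let $\ell$ be the rank of that system. Put $N=|W|\,h^\ell$. We first prove a statement on the elliptic set.

**Theorem 5.1** (Weak correspondence). *For every irreducible representation $\pi$ of $\bar G$ there is a virtual representation $A$ of $\bar G'$ such that*
$$N\,J\chi_{\pi_i}=\chi_{A_i}\quad\text{on the elliptic set of }G'_i$$
*for all large $i$, including $i=\infty$.*

We shall then replace $A$ by an element of $\mathcal E(\bar G')$ and extend the identity to non-elliptic elements.

### 5.1. Results in characteristic zero

**Theorem 5.2.** *Over a local field of characteristic zero the following hold.*

*a) Every virtual character of $\bar G$ agrees on the elliptic set with a unique element of $\mathcal E(\bar G)$. An irreducible square-integrable character has norm $1$ and is orthogonal to all other irreducible tempered characters.*

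*b) If $\Theta\in\mathcal E(\bar G)$ and $\Theta'\in\mathcal E(\bar G')$ satisfy $\Theta(g)=\Theta'(g')$ for all elliptic $g\leftrightarrow g'$, then they satisfy it for all $g\leftrightarrow g'$.*

*c) If $\pi$ is square-integrable, then $J\chi_\pi\neq0$.*

These results are known. Part a) is in [Ka2] and [Ar1]. Part b) is [Ar2, Theorems 6.1 and 6.2], or [MW, XI.4], applied to the common quasi-split inner form, viewed as an endoscopic group of $G$ and of $G'$.

For c), suppose that $J\chi_\pi=0$. Then the stable orbital integrals of a pseudocoefficient $f$ of $\pi$ vanish. The distribution $f\mapsto f(1)$ is stable [Ko3, §3], so $f(1)=0$. But $f(1)$ is the formal degree of $\pi$.

The next proposition is an exact form of an averaging argument of Fu [Fu]. Related forms occur in [KV] and [Ha], and the use of $z$-embeddings is as in [KV].

**Proposition 5.3.** *In characteristic zero, for every irreducible representation $\pi$ of $\bar G$, the function $NJ\chi_\pi$ is the elliptic restriction of the character of a virtual representation of $\bar G'$.*

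**Proof.** It suffices to find a virtual representation of $G'$, since we may then discard the constituents that are non-trivial on $Z_0$.

By [Kal, §5.1], $G$ has a $z$-embedding into a group $G_z$. This group has connected centre and the same derived group, and $G_z(F)=Z(G_z)(F)\,G(F)$. The same holds for the corresponding inner form $G'\subset G_z'$. Irreducible representations extend to these larger groups, and conjugacy classes are unchanged. So we may assume that the centre is connected. Then $G=G'_b$ for a basic class $b\in B(G')$ [Ko1].

Let $g'\in G'$ be elliptic, with centralizer $T$. Let $Q^\vee\subset X_*(T)$ be the coroot lattice and $\Gamma$ the Galois group. Fix, independently of $g'$, a cocharacter $\mu_0$ whose image in $\pi_1(G')_\Gamma$ is the Kottwitz invariant of $b$.

The conjugacy classes $g\leftrightarrow g'$ are parametrized by the fibre of $B(T)=X_*(T)_\Gamma\to B(G')$ over $b$. Since $T$ is elliptic, this fibre is the image of $\mu_0+Q^\vee$. Write $g_\lambda$ for the class attached to $\lambda\in\mu_0+Q^\vee$.

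For a dominant $\mu\in\mu_0+Q^\vee$, let $r_\mu$ be the representation of the dual group with highest weight $\mu$. By [HKW, Theorem 6.5.2], which rests on [FS], there is a virtual representation $\operatorname{Mant}_{b,\mu}(\pi)$ of $G'$ whose character at every elliptic $g'$ is
$$\pm\sum_\lambda\dim r_\mu[\lambda]\;\chi_\pi(g_\lambda).\tag{5.1}$$
The sign depends only on $\mu$. We have identified the coefficient field of [HKW] with $\mathbb C$.

Choose representatives $\mathcal R$ for $Q^\vee/hQ^\vee$, and consider
$$\sum_{w\in W}\ \sum_{\nu\in\mathcal R}e^{w(\mu_0+\nu)} .$$
This element is $W$-invariant and supported on $\mu_0+Q^\vee$. It is therefore an integral combination of the characters of the $r_\mu$. Its $N$ terms are equally distributed modulo $hQ^\vee$.

The group $\Gamma$ acts on $Q^\vee$ without invariants, through a group of order dividing $h$. So $h$ kills $(Q^\vee)_\Gamma$, and $g_\lambda$ depends only on $\lambda$ modulo $hQ^\vee$. Hence each class $g\leftrightarrow g'$ occurs equally often among the $N$ terms. The corresponding combination of the functions (5.1) is $NJ\chi_\pi$. ∎

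### 5.2. The weak correspondence

**Proof of Theorem 5.1.** By Theorem 1.3 we can choose $Y$ with $\|(1-\mathbf 1_Y)\chi_\pi\|<1/N$. Let $\phi_i$ and $n$ be as in Proposition 4.7. Since $J$ is a contraction commuting with $\mathbf 1_{Y_i}$, part b) of that proposition gives
$$\|J\chi_{\pi_i}-\phi_i\|<1/N\quad\text{for large }i.$$

For large finite $i$, Proposition 5.3 lets us write
$$NJ\chi_{\pi_i}=\chi_{A(i)}+\chi_{B(i)}$$
with virtual representations $A(i)$ and $B(i)$. Here $A(i)$ is supported in the blocks containing a representation of level $\leq n$, and $B(i)$ is supported in the other blocks.

The character $\chi_{B(i)}$ is orthogonal to $\chi_{A(i)}$ and to $\phi_i$. Therefore
$$\|\chi_{B(i)}\|^2=N\,\langle\chi_{B(i)},\,J\chi_{\pi_i}-\phi_i\rangle,$$
which gives $\|\chi_{B(i)}\|<1$. The square of this norm is an integer. So $\chi_{B(i)}$ vanishes on the elliptic set.

By Lemma 3.1, $A(i)$ has level $\leq n+c$, a bound independent of $i$. It thus comes from a virtual representation $A^{(i)}$ of $\bar G'$. By (4.4), the character of $A^{(i)}$ has norm at most $N\|\chi_\pi\|$. By Corollary 4.4, these characters have only finitely many distinct elliptic restrictions.

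Let $A$ be one of the $A^{(i)}$ whose restriction occurs for infinitely many $i$. For these $i$, (4.4) applied to $A-A^{(i)}$ gives $\chi_{A_i}=NJ\chi_{\pi_i}$ on the elliptic set. By Propositions 4.5 and 4.7 a), it follows that $\chi_A=NJ\chi_\pi$ on the elliptic set over $F$. So only one restriction occurs infinitely often, and it occurs for all large $i$. ∎

### 5.3. The full correspondence

**Lemma 5.4.** *Theorem 5.2 a) holds over $F$, and square-integrable characters belong to $\mathcal E(\bar G)$.*

**Proof.** Let $\Theta$ be a virtual character of level $\leq n$. Take a large finite $i$, and let $\Theta'\in\mathcal E(\bar G_i)$ agree with $\Theta_i$ on the elliptic set.

Consider the components of $\Theta'$ in the blocks not meeting $\Theta_i$. They have norm zero, by Corollary 4.4, and they lie in $\mathcal E(\bar G_i)$. So they are zero. Hence $\Theta'$ has level $\leq n+c$, and by Theorem 3.2 it comes from an element of $\mathcal E(\bar G)$. By (4.4), this element agrees with $\Theta$ on the elliptic set.

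Uniqueness and the remaining assertions are transported from $F_i$ by Theorem 3.2 and (4.4). ∎

Let $\Theta\in\mathcal E(\bar G)$. By Theorem 5.1 and Lemma 5.4, there is a unique $\mathbf J\Theta\in\mathcal E(\bar G')$ whose elliptic restriction is $J\Theta$. By (4.4) we also have, for large $i$,
$$(\mathbf J\Theta)_i=J\Theta_i\quad\text{on the elliptic set of }G'_i.\tag{5.2}$$
When $G'=G$, write $\Theta^{st}$ for $\mathbf J\Theta$.

**Proposition 5.5.** *We have $\Theta^{st}(g)=\mathbf J\Theta(g')$ for all $g\leftrightarrow g'$.*

**Proof.** By (5.2), for large finite $i$ the characters $(\Theta^{st})_i$ and $(\mathbf J\Theta)_i$ agree at corresponding elliptic elements. By Theorem 3.2 they lie in the spaces $\mathcal E$. By Theorem 5.2 b), they agree at all corresponding elements. Lift $(g,g')$ by (2.1), and apply Proposition 4.5. ∎

**Proof of Theorem 1.1.** Decompose $\mathcal E(G)$ under translation by $Z_0$. Each eigenspace is a twist of $\mathcal E(\bar G)$ by a character $\prod|\xi_j|^{s_j}$, where the $\xi_j$ are rational characters. These characters are stable. They are also defined on $G'$, and they take equal values at corresponding elements. So it suffices to treat $\bar G$ and $\bar G'$.

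Proposition 5.5 with $G'=G$ says that $\Theta^{st}$ is stable. Together with the uniqueness in Lemma 5.4, this proves b).

By b) for $G'$, the character $\mathbf J\Theta$ is stable. For stable $\Theta$, put
$$\mathbf C(\Theta)=e(G)e(G')\,\mathbf J\Theta .$$
Proposition 5.5 is then the identity in a). Every elliptic element of $G'$ corresponds to one of $G$, so Lemma 5.4 gives uniqueness. Exchanging $G$ and $G'$ gives the inverse map.

Let $\pi$ and $\pi'$ be square-integrable representations of $\bar G$ and $\bar G'$. By Lemma 5.4, the coefficient of $\pi'$ in $\mathbf J\chi_\pi$ is $\langle\chi_{\pi'},J\chi_\pi\rangle$. By Theorem 5.1 and Corollary 4.4, it lies in $N^{-1}\mathbb Z$.

For $G'=G$ and $\pi'=\pi$, this coefficient is $\|\chi_\pi^{st}\|^2$, because $J$ is then an orthogonal projection. It is non-zero by (4.4), (5.2) and Theorem 5.2 c). This proves c). ∎

**Corollary 5.6** (Badulescu [Ba2]). *For $G=GL_n(F)$ and $G'=GL_r(D)$, the map $\mathbf C$ restricts to a bijection between the irreducible essentially square-integrable characters.*

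**Proof.** After a twist we work with $\bar G$ and $\bar G'$. Stable conjugacy is conjugacy in these groups. Their fibres are $GL_n(F_i)$ and an inner form $GL_r(D_i)$.

Let $\pi$ be square-integrable. By (5.2) and Theorem 5.2 a), $\mathbf C(\chi_\pi)_i$ is the irreducible square-integrable character attached to $\pi_i$ in [DKV]. By Theorem 3.2, $\mathbf C(\chi_\pi)$ is irreducible and square-integrable. The same argument applies to $\mathbf C^{-1}$. ∎

## 6. Appendix

Here $F$ is any non-archimedean local field. Let $A_G$ be the maximal split central torus of $G$, which we identify with that of $G'$. Put
$$Z_0=\{\lambda(\varpi):\lambda\in X_*(A_G)\},\qquad\bar G=G/Z_0 .$$

For an elliptic maximal torus $T$, give $T/Z_0$ volume $1$. For class functions on the elliptic set of $\bar G$, put
$$\langle\phi,\psi\rangle=\sum_T|N_G(T)/T|^{-1}\int_{T/Z_0}|D_G(t)|\,\overline{\phi(t)}\,\psi(t)\,dt .$$
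The sum runs over the conjugacy classes of elliptic maximal tori. It may be infinite in characteristic $p$. Locally, the measure on the space of conjugacy classes is $|D_G(t)|\,dt$.

For connected reductive $H$ there is a functorial bijection $H^1(F,H)\simeq\pi_1(H)_{\Gamma,\mathrm{tors}}$ ([Ko2] in characteristic zero, [Th] in characteristic $p$). For elliptic $T$ it has two consequences.

- The map $H^1(F,T_{ad})\to H^1(F,G_{ad})$ is surjective, so $T$ transfers to every inner form.
- The number of conjugacy classes in the stable class of a strongly regular $t\in T$ is $k=|\ker(X_*(T)_\Gamma\to\pi_1(G)_\Gamma)|$. This number is the same for $G'$.

There are thus embeddings $\iota_1,\dots,\iota_k:T\to G$ and $\iota'_1,\dots,\iota'_k:T\to G'$ with the following property. For every strongly regular $t\in T$, the elements $\iota_a(t)$ represent without repetition the classes of $G$ corresponding to $t$, and the elements $\iota'_a(t)$ do the same in $G'$. Define
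$$J\phi(\iota'_bt)=\frac1k\sum_{a=1}^k\phi(\iota_at).$$

The embeddings preserve the discriminant and the normalized measures. Hence $J$ is a contraction between the $L^2$ spaces, and it commutes with multiplication by stable functions. For $G'=G$ it is the orthogonal projection onto the stable functions.
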